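\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\ft}{\mathfrak t}
\newcommand{\OO}{\mathcal O}
\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem*{con}{Consequence}
\newtheorem*{co}{The main conjecture}
\numberwithin{equation}{section}
\begin{document}
\title{On the $p$-adic rank of a group of rational points of an Abelian variety\\
(The case of unbalanced signature)}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $A$ be a simple Abelian variety of dimension $g$ over $\Q$. A subgroup of
rank $r$ in $A(\Q)$ is expected to have $p$-adic closure of dimension
$\min(r,g)$. We bound this dimension from below in terms of the signature of the
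endomorphisms of $A$ over $\Qb$. The conjecture follows, for every prime $p$,
for varieties of CM type with $g>r(r-1)$, and for simple Jacobians of curves
$y^m=f(x)$ with $m>r$ an odd prime and $g\geqslant5r^4$.
\end{abstract}

\section{Introduction}
Let $A$ be an Abelian variety of dimension $g$ over $\Q$, let $\Gamma$ be a
subgroup of rank $r$ in $A(\Q)$, and let $p$ be a prime. The closure of $\Gamma$
in $A(\Q_p)$ is a compact $p$-adic Lie group. We call its dimension the $p$-adic
rank of $\Gamma$ and denote it by $r_p(\Gamma)$. It equals the dimension of the
$\Q_p$-space spanned by the $p$-adic logarithms of the points of $\Gamma$, so
that $r_p(\Gamma)\leqslant\min(r,g)$.

For the group of units of a number field, the value of the analogous invariant
is predicted by the Leopoldt conjecture. For a Jacobian, $g-r_p(A(\Q))$ is the
number of independent differentials available in Chabauty's method. The problem
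of finding $r_p(\Gamma)$ was raised by Poonen in 2007 and later by Bella\"\i che.
The expected answer is recorded by Waldschmidt in \cite{W3}.

\begin{co}
If $A$ is simple over $\Q$, then $r_p(\Gamma)=\min(r,g)$ for every subgroup
$\Gamma\subseteq A(\Q)$ of rank $r$ and every prime $p$.
\end{co}

The strongest general result known to us is the inequality
\begin{equation}
 r_p(\Gamma)\geqslant\frac{rg}{r+2g}
\label{1.1}
\end{equation}
of \cite{W3}, which gives a third of the expected value. Its right hand side is
less than $r/2$, so it settles no case with $2\leqslant r\leqslant g$. The
$p$-adic analytic subgroup theorem \cite{Ma,FP} controls the components of the
logarithm of one point (see \cite{BSW} for recent applications). It yields the
conjecture when $\Gamma\otimes\Q$ lies in the multiples of one point by a field
of endomorphisms defined over $\Q$, which for $\End_\Q(A)=\Z$ means
$r\leqslant1$. A proof of the $p$-adic Schanuel conjecture was announced by
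OpenAI in December 2026 (see \cite[\S1]{Bl}). That conjecture concerns the
ordinary exponential function, and we make no use of it.

We improve \eqref{1.1} by means of endomorphisms that are defined only over
$\Qb$ and so need not act on $A(\Q)$ at all. This proves the main conjecture,
unconditionally and for all $p$, in families of Abelian varieties with
$\End_\Q(A)=\Z$ in which $r\leqslant g$ and $r$ is as large as we wish. We do not
prove it in general. In particular, our method adds nothing to \eqref{1.1} when
$\End_{\Qb}(A)=\Z$.

The contents of the sections are as follows.

Section~2 contains the transcendence argument. To an idempotent $e$ of
$\End_{\Qb}(A)\otimes\Qb$ we attach its rank $a$ on the Lie algebra of $A$ and
its rank $h$ on the first homology of $A$. Theorem~1 asserts that, under suitable
conditions, the $e$-components of the logarithms of $r$ points span a space of
dimension at least $ra/(r+h)$. For $e=1$ this is \eqref{1.1}. The gain comes from
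idempotents with $a>h/2$.

To prove Theorem~1, we tensor $A$ with the integers of a number field $L$, cut out
a subvariety by $e$, and differentiate along the directions that belong to all
embeddings of $L$ but one. The use of a field of coefficients in this manner goes
back to Bertrand and Masser \cite{BM}. The estimate that we then apply
(Proposition~\ref{p2.2}) is a form of Waldschmidt's algebraic subgroup theorem
\cite{W2}. We include a proof, based on Laurent's interpolation determinants
\cite{La2} and Philippon's zero estimate \cite{Ph}. The obstructing subvariety is
chosen canonically, so that it inherits all symmetries of the problem, and the
simplicity of $A$ then makes it harmless. For tori, extremal subgroups were used
by Roy \cite{Ro}, and Galois symmetry by Laurent \cite{La1}.

In Section~3 we apply Theorem~1 to the main conjecture. For varieties of CM type
we obtain $r_p(\Gamma)\geqslant rg/(r+g)$ (Theorem~2). This has the same shape as
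the bound of \cite{W1} for tori. It gives half of the expected value in all cases,
and the full value if $g>r(r-1)$ or $r>g(g-1)$. We also extend a transversality
theorem of Matev from rank one to higher rank.

In Section~4 we treat the Jacobians of the curves $y^m=f(x)$, where $m$ is an odd
prime. If such a Jacobian is simple over $\Q$, then the main conjecture holds for
$r=2$ as soon as $g\geqslant7$, and for any $r<m$ as soon as $g\geqslant5r^4$
(Theorem~3). Proposition~\ref{p4.2} supplies examples of every rank.

\section{Preliminary results}
We fix embeddings of $\Qb$ into $\Qb_p$ and into $\mathbb C$, and write $G_\Q$ for
the Galois group of $\Qb/\Q$. For an Abelian variety $B$ over $\Qb$, the Lie
algebra $\Lie B$ is a $\Qb$-space, and
\[
 \log\colon B(\Qb_p)\to\Lie B\otimes_{\Qb}\Qb_p
\]
denotes the $p$-adic logarithm. It commutes with homomorphisms, and its kernel is
the torsion subgroup.

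Let $B\neq0$, let $\Lambda\subset B(\Qb)$ be a finitely generated group, and let
$W$ be a $\Qb$-subspace of $\Lie B$. By $n(B,\Lambda,W)$ we denote the dimension
of the $\Qb_p$-space spanned by the image of $\log\Lambda$ in
$(\Lie B/W)\otimes\Qb_p$. For an Abelian subvariety $C\subseteq B$ put
\begin{align*}
 \alpha(C)&=\dim\bigl(\Lie B/(W+\Lie C)\bigr),\\
 \beta(C)&=\rk\bigl(\Lambda/(\Lambda\cap C)\bigr)+2\dim(B/C).
\end{align*}

We need the following case of the zero estimate.

\begin{prop}\label{p2.1}
{\rm(\cite[Th\'eor\`eme 2.1]{Ph}).} Let $B\subset\mathbb P^N$ have dimension $g$.
There is a constant $c$, depending only on the embedded variety, with the
following property. Let $\Sigma\subset B(\Qb)$ be a finite set containing $0$, and
let $T,D$ be natural numbers. Suppose that a form of degree $D$, not identically
zero on $B$, vanishes to order greater than $gT$ along $W$ at all sums of $g$
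elements of $\Sigma$. Then there is an Abelian subvariety $C\neq B$ such that
\[
 T^{\dim(W/(W\cap\Lie C))}\cdot\bigl|(\Sigma+C)/C\bigr|\leqslant cD^{\dim(B/C)}.
\]
\end{prop}

\begin{prop}\label{p2.2}
Put $\kappa=\alpha(0)/\beta(0)$, and suppose that
$\alpha(C)\leqslant\kappa\beta(C)$ for all $C$. Then
$n(B,\Lambda,W)\geqslant\kappa\rk\Lambda$.
\end{prop}
{\bf Proof.} In this proof we write $g=\dim B$, $w=\dim W$, $s=\rk\Lambda$ and
$n=n(B,\Lambda,W)$. We may assume that $s\geqslant1$. Then
$\kappa=(g-w)/(s+2g)<1/2$, and we fix $\theta$ with $\kappa<\theta<1/2$. The
constants $c_1,c_2,\ldots$ below do not depend on the parameter $T$.

1. Embed $B$ into $\mathbb P^N$ so that the origin is $(1:0:\ldots:0)$, and put
$\xi=(1,X_1/X_0,\ldots,X_N/X_0)$. Let $\mathcal A=(\mathcal A_0,\ldots,\mathcal
A_N)$ be bihomogeneous forms that represent addition on a Zariski neighbourhood of
$(0,0)$, normalized by $\mathcal A_0(\xi(0),\xi(0))=1$. Choose a basis of $\Lie B$
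whose first $w$ vectors span $W$. All these data and the points of $\Lambda$ are
defined over a number field $k$. Let $K$ be the closure of $k$ in $\Qb_p$ and
$\OO$ its ring of integers.

The components of $\xi(\exp z)$, where $\exp$ is the local inverse of $\log$, are
power series in the coordinates of $z\in\Lie B$ that converge near $0$. After
multiplying the basis by a power of $p$, we may assume that $\exp$ is a
homomorphism on $(p\OO)^g$ and that both $\xi(\exp z)$ and
\[
 u(x,z)=\mathcal A_0\bigl(\xi(\exp x),\xi(\exp z)\bigr)
\]
have coefficients in $\OO$. The constant term of $u$ is $1$, and
\begin{equation}
 \mathcal A\bigl(\xi(\exp x),\xi(\exp z)\bigr)=u(x,z)\,\xi(\exp(x+z)),
 \qquad x,z\in(p\OO)^g.
\label{2.1}
\end{equation}
Multiplying $\Lambda$ by a natural number changes none of $\alpha,\beta,n$. Since
$B(K)$ is compact, we may therefore assume that $\Lambda$ lies in
$\exp((p\OO)^g)$ and is free with a basis $\gamma_1,\ldots,\gamma_s$. Let
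$\Lambda(S)$ be the set of all $\sum m_i\gamma_i$ with $0\leqslant m_i\leqslant S$.

2. For a large integer $T$ put $S=\lfloor T^\theta\rfloor$ and
$D=\lfloor T^{1-2\theta}\rfloor$. For $\gamma\in\Lambda(gS)$ and a multi-index
$\tau=(\tau_1,\ldots,\tau_w)$ with $|\tau|\leqslant gT$, consider the following
functional on forms $F$ of degree $D$ over $k$:
\[
 \lambda_{\gamma,\tau}(F)=\partial_{z_1}^{\tau_1}\cdots\partial_{z_w}^{\tau_w}
 F\bigl(\mathcal A(\xi(\gamma),\xi(\exp z))\bigr)\Big|_{z=0}\in k.
\]
Suppose that all these functionals kill a form $F$ that is not identically zero on
$B$. By \eqref{2.1}, $F$ vanishes to order greater than $gT$ along $W$ on
$\Lambda(gS)$. Apply Proposition~\ref{p2.1} to $\Sigma=\Lambda(S)$. We have
\[
 \dim\frac{W}{W\cap\Lie C}=\dim(B/C)-\alpha(C),\qquad
 \bigl|(\Sigma+C)/C\bigr|\geqslant S^{\rk(\Lambda/(\Lambda\cap C))}.
\]
Hence $T^{\theta\beta(C)-\alpha(C)}\leqslant c_1$ for some $C\neq B$. The exponent
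is at least $(\theta-\kappa)\beta(C)\geqslant2(\theta-\kappa)$, so this is
impossible for large $T$.

Take $R=\binom{D+g}{g}$ monomials $F_1,\ldots,F_R$ of degree $D$ that are linearly
independent on $B$. By what we have just shown, one can choose functionals
$\lambda_1,\ldots,\lambda_R$ among the $\lambda_{\gamma,\tau}$ so that
$\Delta=\det(\lambda_i(F_j))\neq0$.

3. We bound $|\Delta|_p$ from below. The ring $k[\xi]$ is the coordinate ring of an
affine open subset of $B$, so it is stable under the invariant derivations. Thus
each differentiation acts on polynomials in $\xi$ by a fixed polynomial vector
field. It raises the degree by a bounded amount. At a place $v$ of $k$ it
multiplies the norm of a polynomial by at most a constant times its degree if $v$
is Archimedean, and by at most a constant otherwise. The latter constant is $1$
for almost all $v$. Therefore
\[
 \ln|\lambda_{\gamma,\tau}(F_j)|_v\leqslant
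 c_2D\ln\|\xi(\gamma)\|_v+c(v)\,T\ln T,
\]
where $\|\cdot\|_v$ is the maximum norm, $c(v)\geqslant0$, and $c(v)=0$ for almost
all $v$. The logarithmic height of $\gamma\in\Lambda(gS)$ is at most $c_3S^2$, and
$DS^2\leqslant T$. Expanding $\Delta$ and using the product formula, we get
\begin{equation}
 \ln|\Delta|_p\geqslant-c_4RT\ln T.
\label{2.2}
\end{equation}

4. We bound $|\Delta|_p$ from above. Let $V\subseteq K^g$ be the $K$-span of the
first $w$ basis vectors and $\log\Lambda$. Its dimension is $\nu=w+n$, and
$\nu\geqslant1$ because $s\geqslant1$. Complete these $w$ vectors to a basis of
$V\cap\OO^g$, and let $y_1,\ldots,y_\nu$ be the corresponding coordinates on $V$.
The restriction $\varphi_j$ of $F_j(\xi(\exp z))$ to $V$ belongs to $\OO[[y]]$, and
the $y$-coordinates of $x=\log\gamma$ belong to $p\OO$. By \eqref{2.1},
$\lambda_{\gamma,\tau}(F_j)=\tilde\lambda_{\gamma,\tau}(\varphi_j)$, where
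\[
 \tilde\lambda_{\gamma,\tau}(\varphi)=
 \partial_z^\tau\bigl(u(x,z)^D\varphi(x+z)\bigr)\Big|_{z=0},
 \qquad z=(z_1,\ldots,z_w,0,\ldots,0).
\]
For a monomial $y^\mu$ we have
$|\tilde\lambda_{\gamma,\tau}(y^\mu)|_p\leqslant p^{gT-|\mu|}$. Expanding the
$\varphi_j$, we write $\Delta$ as a convergent $\OO$-linear combination of
determinants $\det(\tilde\lambda_i(y^{\mu_j}))$ with pairwise distinct
$\mu_1,\ldots,\mu_R$. At most $R/2$ multi-indices satisfy
$|\mu|\leqslant(R/2)^{1/\nu}-1$. Hence
\begin{equation}
 \frac{\ln|\Delta|_p}{\ln p}\leqslant gRT-\frac R2\Bigl((R/2)^{1/\nu}-1\Bigr).
\label{2.3}
\end{equation}

It follows from \eqref{2.2} and \eqref{2.3} that $R^{1/\nu}\leqslant c_5T\ln T$.
Since $R\geqslant D^g/g!$ and $T$ is arbitrarily large, we get
$g(1-2\theta)\leqslant w+n$. Letting $\theta$ tend to $\kappa$, we obtain
$n\geqslant g-w-2g\kappa=\kappa s$, as required. \qed

\medskip
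The next statement removes the hypothesis of Proposition~\ref{p2.2}.

\begin{prop}\label{p2.3}
Let $\kappa$ be the maximum of $\alpha(C)/\beta(C)$ over all $C\neq B$. Among the
Abelian subvarieties with $\alpha(C)=\kappa\beta(C)$ there is a smallest one
$C_0$. It is different from $B$ and has the following properties:
\begin{itemize}
\item[{\rm(a)}] $n(B,\Lambda,W)\geqslant\kappa\rk(\Lambda/(\Lambda\cap C_0))$;
\item[{\rm(b)}] $\phi(C_0)=C_0$ for every isogeny $\phi\colon B\to B$ that maps
$\Lambda$ and $W$ into themselves;
\item[{\rm(c)}] if $B$ is defined over $\Q$, and $\Lambda$ and $W$ are stable under
$G_\Q$, then $C_0$ is defined over $\Q$.
\end{itemize}
\end{prop}
{\bf Proof.} The maximum exists, since $\alpha$ and $\beta$ take finitely many
values. Let $C,C'$ be Abelian subvarieties and $C''$ the identity component of
$C\cap C'$. The spaces $\Lambda_C=(\Lambda\cap C)\otimes\Q$ satisfy
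$\Lambda_C\cap\Lambda_{C'}=\Lambda_{C''}$ and
$\Lambda_C+\Lambda_{C'}\subseteq\Lambda_{C+C'}$. Hence
\[
 \beta(C+C')+\beta(C'')\leqslant\beta(C)+\beta(C').
\]
The sum of $W+\Lie C$ and $W+\Lie C'$ is $W+\Lie(C+C')$, and their intersection
contains $W+\Lie C''$. Hence
\[
 \alpha(C+C')+\alpha(C'')\geqslant\alpha(C)+\alpha(C').
\]
So if the non-negative function $\kappa\beta-\alpha$ vanishes at $C$ and $C'$, it
vanishes at $C''$. Therefore its zero $C_0$ of least dimension is contained in all
its other zeros. By the definition of $\kappa$ we have $C_0\neq B$.

The variety $B/C_0$, with the images of $\Lambda$ and $W$, satisfies the hypothesis
of Proposition~\ref{p2.2} with the same $\kappa$. Passing to this quotient does not
increase $n$, which gives (a). An isogeny $\phi$ as in (b) induces automorphisms of
$\Lie B$ and $B(\Qb)\otimes\Q$ that map $W$ and $\Lambda\otimes\Q$ onto themselves.
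Thus $C\mapsto\phi(C)$ preserves $\alpha$, $\beta$ and dimension, and so it fixes
$C_0$. In the situation of (c) the same holds for $C\mapsto\sigma(C)$,
$\sigma\in G_\Q$. \qed

\medskip
Now let $A$ be an Abelian variety over $\Qb$. Put
\[
 E=\End_{\Qb}(A)\otimes\Q,\qquad \ft=\Lie A,\qquad H=H_1(A(\mathbb C),\Q).
\]
The semisimple algebra $E\otimes_\Q\Qb$ acts $\Qb$-linearly on $\ft$ and on
$H\otimes\Qb$. The second module is faithful. The first is isomorphic to a quotient
of the second, because this is so over $\mathbb C$. For an idempotent
$e\in E\otimes\Qb$ we put
\[
 a(e)=\dim e\ft,\qquad h(e)=\dim e(H\otimes\Qb),\qquad b(e)=h(e)-a(e)\geqslant0,
\]
and call $(a(e),b(e))$ the signature of $e$.

If $A$ is defined over $\Q$, then $G_\Q$ acts semilinearly on $\ft$. We let it act
on both factors of $E\otimes\Qb$. Then
\begin{equation}
 \sigma(xv)=\sigma(x)\sigma(v),\qquad x\in E\otimes\Qb,\quad v\in\ft.
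\label{2.4}
\end{equation}
We call $e$ \emph{invariant} if it is fixed by this diagonal action.

\begin{theorem}
Let $e\neq0$ be an idempotent of $E\otimes\Qb$, let $W_0$ be a $\Qb$-subspace of
$e\ft$, and let $P_1,\ldots,P_r\in A(\Qb)$. Assume one of the following:
\begin{itemize}
\item[{\rm({\it i})}] the multiples of $(P_1,\ldots,P_r)$ are Zariski dense in
$A^r$;
\item[{\rm({\it ii})}] $A$ is defined and simple over $\Q$, the $P_i$ are
$\Z$-independent points of $A(\Q)$, the idempotent $e$ is invariant, and $W_0$ is
stable under $G_\Q$.
\end{itemize}
Then the images of $e\log P_1,\ldots,e\log P_r$ in $(e\ft/W_0)\otimes\Qb_p$ span a
space of dimension
\[
 n\geqslant\frac{r\,(a(e)-\dim W_0)}{r+h(e)}.
\]
\end{theorem}
{\bf Proof.} Let $\Gamma\cong\Z^r$ be the group generated by the $P_i$. Choose a
Galois number field $L\subset\Qb$ with $e\in E\otimes L$, and put $d=[L:\Q]$. Let
$\hat A=A\otimes\OO_L$. A basis of $\OO_L$ identifies this Abelian variety with
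$A^d$, and
\[
 \hat A(\Qb)=A(\Qb)\otimes\OO_L,\qquad \Lie\hat A=\ft\otimes_\Q L,\qquad
 H_1(\hat A(\mathbb C),\Q)=H\otimes_\Q L.
\]
Take a natural number $M$ such that $\varepsilon=Me$ lies in
$\End_{\Qb}(A)\otimes\OO_L$. Then $\varepsilon$ is an endomorphism of $\hat A$ that
commutes with $\OO_L$. Put
\[
 B=\varepsilon\hat A,\qquad \Lambda=\varepsilon(\Gamma\otimes\OO_L).
\]
The first homology of $B$ is $e(H\otimes L)$, so $2\dim B=d\,h(e)>0$. Also
$\rk\Lambda\leqslant dr$.

Let $\pi\colon\ft\otimes_\Q L\to\ft$ be the $\Qb$-linear map $v\otimes c\mapsto cv$.
It commutes with $E\otimes L$, so $\pi(\Lie B)=e\ft$. Put
\[
 W=\{\,v\in\Lie B\mid\pi(v)\in W_0\,\}.
\]
Then $\pi$ identifies $\Lie B/W$ with $e\ft/W_0$. For $P\in\Gamma$ and $c\in\OO_L$
we have $\pi\bigl(\log\varepsilon(P\otimes c)\bigr)=Mc\cdot e\log P$. Therefore
$n(B,\Lambda,W)=n$.

Let $\kappa$ and $C_0$ be attached to $(B,\Lambda,W)$ by Proposition~\ref{p2.3}.
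Then
\begin{equation}
 \kappa\geqslant\frac{\alpha(0)}{\beta(0)}\geqslant
 \frac{a(e)-\dim W_0}{d\,(r+h(e))}.
\label{2.5}
\end{equation}
A non-zero element of $\OO_L$ acts on $B$ as an isogeny and maps $\Lambda$ and $W$
into themselves. So $C_0$ is stable under $\OO_L$, and $\varepsilon$ induces an
$L$-linear map
\[
 \psi\colon\Gamma\otimes L\to(B/C_0)(\Qb)\otimes\Q.
\]
\begin{lemma}
The map $\psi$ is injective.
\end{lemma}
{\bf Proof.} For $c\in\OO_L$ let $j_c\colon A\to B/C_0$ be the homomorphism
$x\mapsto\varepsilon(x\otimes c)$. If $c\neq0$, then $j_c\neq0$. Indeed, otherwise
the $\OO_L$-stable variety $C_0$ would contain $\varepsilon c\hat A=B$.

Assume ({\it i}), and let $\sum P_i\otimes c_i\in\ker\psi$, where $c_i\in\OO_L$.
The homomorphism $(x_1,\ldots,x_r)\mapsto\sum j_{c_i}(x_i)$ from $A^r$ to $B/C_0$
sends $(P_1,\ldots,P_r)$ to a torsion point. By density its image is finite, so it
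is zero. Hence all $c_i$ vanish.

Assume ({\it ii}). We give $\hat A$ the structure over $\Q$ for which
$\sigma(x\otimes c)=\sigma(x)\otimes\sigma(c)$. This is the twist of $A^d$ by the
integral representation of $G_\Q$ on $\OO_L$. Since $e$ is invariant, $\varepsilon$
and $B$ are defined over $\Q$. The map $\pi$ commutes with $G_\Q$, so $W$ is stable
under $G_\Q$, and so is $\Lambda$. By Proposition~\ref{p2.3}(c), $C_0$ is defined
over $\Q$. Thus the $L$-space $\ker\psi$ is stable under the Galois group of $L/\Q$,
and hence it is spanned by elements of $\Gamma\otimes1$. If it is non-zero, then
$j_1$ kills a point of infinite order. But $j_1$ is defined over $\Q$ and $A$ is
simple over $\Q$, so $j_1=0$. This contradiction proves the lemma.

By the lemma, $\rk(\Lambda/(\Lambda\cap C_0))=dr$. The theorem now follows from
Proposition~\ref{p2.3}(a) and \eqref{2.5}. \qed

\medskip
The integrality of $n$ turns this bound into an exact value when $b(e)$ is small.
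Put
\[
 \delta_r(e)=a(e)-(r-1)\,b(e).
\]
This number is additive on orthogonal idempotents.

\begin{con}
Let $A$ be simple over $\Q$, let $\Gamma\subseteq A(\Q)$ have rank $r\geqslant1$, and
let $e$ be an invariant idempotent. Then for every prime $p$
\begin{equation}
 r_p(\Gamma)\geqslant\frac{r\,a(e)}{r+h(e)}.
\label{2.6}
\end{equation}
If $\delta_r(e)>r(r-1)$, then $r_p(\Gamma)=r$.
\end{con}
Indeed, $r_p(\Gamma)$ is also the dimension of the $\Qb_p$-span of $\log\Gamma$, and
applying $e$ does not increase this dimension. So \eqref{2.6} is Theorem~1({\it ii})
with $W_0=0$. The inequality $\delta_r(e)>r(r-1)$ is equivalent to
$r\,a(e)>(r-1)(r+h(e))$.

\section{The main conjecture for varieties of CM type}
In this section $A$ is an Abelian variety of dimension $g$, defined and simple over
$\Q$. It need not be simple over $\Qb$.

Let $Z$ be the center of $E$. The primitive idempotents $e_\iota$ of $Z\otimes\Qb$
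correspond to the homomorphisms $\iota\colon Z\to\Qb$. The diagonal action of $G_\Q$
permutes them. It preserves $a(e_\iota)$ by \eqref{2.4}. It preserves $h(e_\iota)$
because the trace of an endomorphism on $H$ is a rational number that does not
change under conjugation. Thus the sum of all $e_\iota$ whose signatures lie in any
prescribed set is an invariant idempotent.

We say that $A$ is of CM type if every simple factor of $A$ over $\Qb$ has complex
multiplication.

\begin{prop}\label{p3.1}
If $A$ is of CM type, then there is an invariant central idempotent $e$ with
$e(H\otimes\Qb)\cong\ft$ as $E\otimes\Qb$-modules. In particular, $a(e)=h(e)=g$.
\end{prop}
{\bf Proof.} Over $\Qb$ the variety $A$ is isogenous to $\prod A_i^{n_i}$, where the
$A_i$ are simple and pairwise non-isogenous. The endomorphism algebra $Z_i$ of $A_i$
is a field of degree $2\dim A_i$. Hence $E\cong\prod M_{n_i}(Z_i)$ and
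$H\cong\bigoplus Z_i^{n_i}$, so each $e_\iota(H\otimes\Qb)$ is an irreducible module.
Its quotient $e_\iota\ft$ is either zero or isomorphic to it. It remains to take for
$e$ the sum of all $e_\iota$ with $a(e_\iota)\neq0$. \qed

\begin{theorem}
Let $A$ be of CM type, and let $\Gamma\subseteq A(\Q)$ have rank $r$. Then for every
prime $p$
\[
 r_p(\Gamma)\geqslant\frac{rg}{r+g}\geqslant\frac12\min(r,g).
\]
If $g>r(r-1)$ or $r>g(g-1)$, then the main conjecture holds for $\Gamma$.
\end{theorem}
{\bf Proof.} Apply \eqref{2.6} to the idempotent of Proposition~\ref{p3.1}. The number
$rg/(r+g)$ exceeds $r-1$ if $g>r(r-1)$, and it exceeds $g-1$ if $r>g(g-1)$. \qed

\medskip
{\bf Remark 1.} Suppose that $A$ is isogenous over $\Qb$ to a power of one CM elliptic
curve. Then an imaginary quadratic order acts on $\ft$ by scalars, and Theorem~2 can be
obtained by applying the method of \cite{W3} to the module generated by $\Gamma$. For
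other CM types, enlarging $\Gamma$ by endomorphisms also enlarges the span of its
logarithms in general. The subspace $W$ in the proof of Theorem~1 absorbs the extra
directions.

{\bf Remark 2.} The first case that Theorem~2 leaves open is $r=g=2$. Here
$rg/(r+g)=1$, just as in the four exponentials problem.

\medskip
If some endomorphisms are defined over $\Q$, the range of Theorem~2 widens for the full
group of rational points.

\begin{prop}\label{p3.2}
Let $A$ be of CM type, and suppose that $k=\End_\Q(A)\otimes\Q$ is a field. Write
$g=g_0[k:\Q]$ and $\rk A(\Q)=r_0[k:\Q]$. If $g_0>r_0(r_0-1)$ or $r_0>g_0(g_0-1)$, then
the main conjecture holds for $\Gamma=A(\Q)$.
\end{prop}
{\bf Proof.} We may assume that $r_0\geqslant1$. Let $P_1,\ldots,P_{r_0}\in A(\Q)$ be
independent over $k$. The Zariski closure of the multiples of $(P_1,\ldots,P_{r_0})$ is
defined over $\Q$. If it were a proper subgroup of $A^{r_0}$, it would be killed by a
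non-zero homomorphism $A^{r_0}\to A$ over $\Q$, contrary to independence. So condition
({\it i}) of Theorem~1 holds.

Let $e$ be as in Proposition~\ref{p3.1}, and let $e'$ run over the primitive idempotents
of $k\otimes\Qb$. The Lie algebra of $A$ over $\Q$ is a $k$-space of dimension $g_0$, so
$a(ee')=h(ee')=g_0$. The $\Qb_p$-span of $\log A(\Q)$ is a module over $k\otimes\Qb_p$.
Hence it is the direct sum of its $[k:\Q]$ components, which are spanned by the vectors
$ee'\log P_i$. By Theorem~1 each component has dimension at least $r_0g_0/(r_0+g_0)$, and
this exceeds $\min(r_0,g_0)-1$. \qed

\medskip
The last statement of this section does not require complex multiplication.

\begin{prop}\label{p3.3}
Let $\Gamma\subseteq A(\Q)$ have rank $r\geqslant1$, and suppose that
$\delta_r(e)>r^2$ for some invariant idempotent $e$. Then the span of $\log\Gamma$
contains no non-zero vector of $\ft$ that is rational over $\Q$.
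\end{prop}
{\bf Proof.} Let $P_1,\ldots,P_r\in\Gamma$ be independent, and let
$v=\sum x_i\log P_i$ be rational. By \eqref{2.4} the space $W_0=\Qb\cdot ev$ is stable
under $G_\Q$. The condition $\delta_r(e)>r^2$ means that
$r(a(e)-1)>(r-1)(r+h(e))$. By Theorem~1 the vectors $e\log P_i$ are therefore linearly
independent modulo $W_0$. Since $\sum x_ie\log P_i=ev\in W_0$, all $x_i$ vanish. \qed

\medskip
Suppose that $A$ is the Jacobian of a curve $X$ and that Proposition~\ref{p3.3} applies to
$\Gamma=A(\Q)$. The tangent vector of $X$ at a point $x\in X(\Q)$ is rational. Hence some
regular differential over $\Q_p$ annihilates $\log A(\Q)$ and does not vanish at $x$. In
other words, every rational point is a simple zero of one of the integrals of Chabauty's
method. For simple Jacobians of rank one this was proved by Matev \cite{Ma}, with no
condition on the signature.

\section{Proof of Theorem~3}
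Let $m$ be an odd prime and $f\in\Q[x]$ a polynomial of degree $d\geqslant2$ without
multiple roots. Let $J$ be the Jacobian of the smooth projective model of the curve
$y^m=f(x)$. Put
\[
 h=\begin{cases}d-1&\text{if $m\nmid d$,}\\ d-2&\text{if $m\mid d$,}\end{cases}
 \qquad a_j=\Bigl\lceil\frac{jd}m\Bigr\rceil-1\quad(1\leqslant j\leqslant m-1).
\]
Then $a_j+a_{m-j}=h$, $a_j<jd/m$ and $h\geqslant d/3$. The dimension of $J$ is
$g=(m-1)h/2$. For a natural number $r$ we put
\[
 \Phi_r(m,d)=\sum_{i=1}^{m-1}\max(0,\,h-ra_i).
\]
\begin{prop}\label{p4.1}
The variety $J$ has an invariant idempotent $e$ with $\delta_r(e)=\Phi_r(m,d)$.
\end{prop}
{\bf Proof.} For an $m$-th root of unity $\zeta$, let $[\zeta]$ be the automorphism of $J$
induced by $(x,y)\mapsto(x,\zeta y)$. The elements
\[
 e_j=\frac1m\sum_{\zeta^m=1}[\zeta]\otimes\zeta^j,\qquad1\leqslant j\leqslant m-1,
\]
are orthogonal idempotents. Each of them is invariant, since $\sigma$ sends $[\zeta]$ to
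$[\sigma(\zeta)]$.

The differentials $x^{i-1}dx/y^j$ with $1\leqslant j\leqslant m-1$ and
$1\leqslant i<jd/m$ are regular. There are $g$ of them, so they form a basis of the dual of
$\ft$. The automorphism $[\zeta]$ multiplies such a differential by $\zeta^{-j}$. Hence
$a(e_j)=a_j$. The quotient of the curve by the automorphisms $[\zeta]$ is $\mathbb P^1$, so
$H$ is a vector space over the $m$-th cyclotomic field. Hence $h(e_j)=2g/(m-1)=h$. It
follows that $\delta_r(e_{m-i})=h-ra_i$, and we take for $e$ the sum of those $e_{m-i}$ for
which this number is positive. \qed

\begin{theorem}
Suppose that $J$ is simple over $\Q$, and let $\Gamma\subseteq J(\Q)$ have rank
$r\geqslant2$. If $\Phi_r(m,d)>r(r-1)$, then $r_p(\Gamma)=r$ for every prime $p$. This
condition is satisfied in each of the following cases:
\begin{itemize}
\item[{\rm({\it i})}] $m>r$ and $g\geqslant5r^4$;
\item[{\rm({\it ii})}] $r=2$ and $g\geqslant7$.
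\end{itemize}
\end{theorem}
{\bf Proof.} The first assertion follows from Proposition~\ref{p4.1} and the consequence of
Theorem~1. It remains to estimate $\Phi_r=\Phi_r(m,d)$.

1. Assume ({\it i}), and let $m\geqslant6r$. For $1\leqslant i\leqslant m/(6r)$ we have
$ra_i<d/6\leqslant h/2$. There are at least $m/(12r)$ such indices, so
\[
 \Phi_r>\frac{hm}{24r}>\frac g{12r}\geqslant\frac{5r^3}{12}>r(r-1).
\]

2. Assume ({\it i}), and let $r<m<6r$. Then
\[
 d>h=\frac{2g}{m-1}>\frac{5r^3}3\geqslant r^3+r+2=(r+1)(r^2-r+2).
\]
The term with $i=1$ already gives
\[
 \Phi_r\geqslant h-ra_1>d-2-\frac{rd}m\geqslant\frac d{r+1}-2>r(r-1).
\]

3. Assume ({\it ii}). We have to show that $\Phi_2>2$. If $m=3$, then $d\geqslant8$. The
number $h-2a_1$ equals $3,3,3,4$ for $d=8,9,10,11$, and it exceeds $d/3-2\geqslant2$ for
$d\geqslant12$.

Let $m\geqslant5$. If $d=4$ or $d=5$, then $a_1=0$ and $h\geqslant3$. If $d=6$, then
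$a_1\leqslant1$ and $h=5$. If $d\geqslant7$, then $h-2a_1>3d/5-2>2$. Finally, if
$d\leqslant3$, then $g\geqslant7$ forces $m\geqslant11$. In this case $a_1=a_2=a_3=0$, and
$\Phi_2\geqslant3h\geqslant3$. \qed

\medskip
The simplicity assumption holds for a general $f$. Namely, Zarhin \cite{Za} proved that if
$d\geqslant5$ and $f$ is irreducible with Galois group $S_d$ or $A_d$, then
$\End_{\Qb}(J)$ is the ring of integers of the $m$-th cyclotomic field, generated by the
$[\zeta]$. For such $f$ the variety $J$ is absolutely simple and $\End_\Q(J)=\Z$. We now
check that these Jacobians can have large rank.

\begin{prop}\label{p4.2}
Let $d\geqslant5$, $m\nmid d$ and $r<d$. Then there is $f\in\Q[x]$ of degree $d$ with Galois
group $S_d$ such that $\rk J(\Q)\geqslant r$.
\end{prop}
{\bf Proof.} Take distinct primes $q,q_1,q_2,q_3$ greater than $d$ and $m$, with
$q_j\not\equiv1\pmod m$. Choose a monic $f_0\in\Z[x]$ of degree $d$ with the following
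reductions. Modulo $q$ it is $(x-1)\cdots(x-d)$. Modulo $q_1$ it is irreducible. Modulo
$q_2$ it has an irreducible factor of degree $d-1$. Modulo $q_3$ it is the product of an
irreducible quadratic and $d-2$ distinct linear factors.

Every residue modulo $q_j$ is an $m$-th power. So there are integers $y_1,\ldots,y_r$ with
$y_i^m\equiv f_0(i)\pmod{qq_1q_2q_3}$, and they are divisible by $q$. Let $f_1$ be the
polynomial of degree less than $r$ with $f_1(i)=y_i^m-f_0(i)$ for $1\leqslant i\leqslant r$,
and put $f=f_0+f_1$. By the Lagrange formula, $f$ and $f_0$ have the same reductions at our
four primes. Thus the Galois group of $f$ is transitive and contains a $(d-1)$-cycle and a
transposition, so it is $S_d$.

The curve has a single point $\infty$ at infinity. Fix $\zeta\neq1$. The classes of
$(\rho,0)-\infty$, where $\rho$ runs over the roots of $f$, identify the kernel of
$1-[\zeta]$ with $\mathbb F_m^d/\langle(1,\ldots,1)\rangle$ (see \cite{Sc}). The same is true
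modulo $q$. The Galois group of $f$ over $\Q(\zeta)$ contains $A_d$, which fixes no non-zero
element of this module, since $m\nmid d$. As $1-[\zeta]$ is nilpotent on $J[m]$, the group
$J(\Q(\zeta))$ has no point of order $m$.

Let $P_i\in J(\Q)$ be the class of $(i,y_i)-\infty$, and suppose that $\sum n_iP_i=0$. The
reductions of $P_1,\ldots,P_r$ modulo $q$ are the classes of $(i,0)-\infty$. They are
independent over $\mathbb F_m$, because $r<d$. So $m$ divides all $n_i$. The point
$\sum(n_i/m)P_i$ is killed by $m$, hence it is zero. Repeating this argument, we find that
all $n_i$ vanish. \qed

\medskip
{\bf Examples.} 1. Fix $r\geqslant2$ and an odd prime $m>r$, and take $d$ large and prime to
$m$. Proposition~\ref{p4.2} and Theorem~3 give an absolutely simple Abelian variety with
$\End_\Q(J)=\Z$ and $r$ rational points on it whose $p$-adic logarithms are linearly
independent for every prime $p$.

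2. Let $m=3$ and $d=8$, so that $g=7$, and let $f$ have Galois group $S_8$. For a group of
rank $2$, inequality \eqref{1.1} gives only $r_p(\Gamma)\geqslant7/8$. The idempotent $e_2$
has signature $(5,2)$, so \eqref{2.6} gives $r_p(\Gamma)\geqslant10/9$, that is,
$r_p(\Gamma)=2$.

\end{document}
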